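# The stability conjecture for area-preserving surface diffeomorphisms in the $C^r$ topology, $r<3/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $C^2$ area-preserving diffeomorphism of a closed surface is either Anosov or a $C^r$ limit of diffeomorphisms with an elliptic periodic orbit, for every $r<3/2$. Hence $C^r$ structural stability implies the Anosov property for these maps. For $r<8/7$, a $C^r$ generic map is Anosov or has dense elliptic points. The case $r=1$ is due to Newhouse (1977). The proof rests on a finite, quantitative version of the critical points of Crovisier and Pujals.

## 1. Introduction

Let $M$ be a closed connected surface with a smooth area form $\omega$, and let $\mathrm{Diff}^k_\omega$ be the group of $C^k$ diffeomorphisms preserving $\omega$. We embed $M$ in a Euclidean space to define the Hölder distances $\|g-f\|_{C^r}$. A periodic orbit is *elliptic* if its derivative at the period satisfies $|\mathrm{tr}|<2$, and *hyperbolic* if $|\mathrm{tr}|>2$.

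The conservative stability conjecture says that if all periodic orbits of all area-preserving maps $C^r$-close to $f$ are hyperbolic, then $f$ is Anosov. It implies that structurally stable maps are Anosov. Berger and Turaev [BT, §1.7] state it for $1\le r\le\infty$ and relate it to Herman's question on the density of positive metric entropy.

### Previous results

Newhouse [N] settled the case $r=1$. He also showed that a $C^1$ generic area-preserving map is Anosov or has dense elliptic points. Mañé [M] proved the $C^1$ stability conjecture for general diffeomorphisms. In higher regularity, elliptic points can be created once a homoclinic tangency is given [N, D].

The $C^1$ theory uses the closing lemma and Franks' lemma [F]. For area-preserving surface maps the closing lemma is now known in $C^\infty$ [AI, CPZ, EH]. Franks' lemma, which changes the derivative along a periodic orbit at a cost independent of the orbit, fails for every $r>1$.

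To my knowledge, the conservative conjecture has not been proved in any topology $C^r$ with $r>1$. A preprint of Gao [G] announces the $C^r$ closing lemma and stability conjecture for general systems. Stability under all perturbations is a stronger hypothesis than ours, and we neither use nor assess that work.

### New results

**Theorem A.** *Let $1\le r<3/2$. Every $f\in\mathrm{Diff}^2_\omega$ that is not Anosov is a $C^r$ limit of maps in $\mathrm{Diff}^\infty_\omega$ having an elliptic periodic orbit.*

**Theorem B.** *If $r<8/7$, the elliptic orbits in Theorem A can be chosen to meet any given nonempty open set.*

Say that $f\in \mathrm{Diff}^2_\omega$ has a property *$C^r$-robustly* if every $g\in\mathrm{Diff}^2_\omega$ with $\|g-f\|_{C^r}$ small enough has it.

**Corollary C (stability conjecture).** *For $1\le r<3/2$ and $f\in\mathrm{Diff}^2_\omega$, the following are equivalent:*

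1. *$f$ is Anosov;*
2. *$f$ is $C^r$ structurally stable, that is, its topological conjugacy class is $C^r$-robust;*
3. *$C^r$-robustly, all periodic orbits are hyperbolic;*
4. *$f$ is $C^r$-robustly transitive;*
5. *$f$ is $C^r$-robustly ergodic.*

Let $\mathcal D^r$ be the $C^r$ closure of $\mathrm{Diff}^\infty_\omega$. It is a complete metric space.

**Corollary D.** *For $1\le r<3/2$:*

1. *the maps that are Anosov or have an elliptic orbit are open and dense in $\mathcal D^r$;*
2. *the maps that are Anosov or have a homoclinic tangency are dense in $\mathcal D^r$;*
3. *the smooth maps with positive metric entropy are dense in $\mathcal D^r$.*

*For $1\le r<8/7$, a generic map in $\mathcal D^r$ is Anosov or has dense elliptic points.*

Item 2 is the conservative form of Palis's density conjecture in these topologies. We do not treat $r\ge3/2$, so the integer cases $r\geq2$ remain open. In Theorems A and B and Corollary C, the map $f$ itself is assumed to be $C^2$.

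### The idea

Crovisier and Pujals [CP] single out *critical vectors* as the obstruction to domination on surfaces. These are unit vectors $u$ with $|Df^nu|^2\le|\det Df^n|$ for all $n\in\mathbb Z$. In our setting the condition reads
$$|Df^nu|\le 1\qquad\text{for all }n\in\mathbb Z .$$
They also show, for dissipative sets without exponential growth, that very close returns of a critical point force a sink.

We replace a critical vector by a *critical window*: a finite orbit segment carrying an approximate solution of the linearized equation, with relative error about $\gamma$, that vanishes at both ends. Up to logarithmic factors, the proof has three steps.

1. The window can be chosen so that all derivatives along it are at most $1/\gamma$. It therefore survives errors of size $\gamma^2$.
2. If a periodic orbit returns within $\gamma^2$ of its window, we cut it there and close one of the two loops. Repeating this gives a different periodic orbit whose window is $\gamma^2$-isolated.
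3. Rotating by an angle about $\gamma$ at the points of this window makes the orbit elliptic. The $C^r$ cost is $\gamma\cdot(\gamma^2)^{1-r}$, which is small for $r<3/2$.

Several ingredients come from elsewhere. The operator $L$ below goes back to Mather [Mt], and the quantity $\Delta$ is a version of the Jitomirskaya–Last length scale [JL]. Lemma 3 is a Birman–Schwinger argument. Shortening orbits by loop erasure and by halving is familiar from ergodic optimization [BQ, H].

### Results we quote

Call $f\in\mathrm{Diff}^\infty_\omega$ *typical* if its periodic points are dense and there are finitely many of each period.

- **(T1)** Typical maps are $C^2$-dense in $\mathrm{Diff}^2_\omega$. Indeed, they are $C^\infty$ generic by [CPZ, Corollary 1.2] and [R], and smooth maps are dense by [Z].
- **(T2)** Let $K$ be a compact invariant set with $f|_K$ chain recurrent. If no nonzero vector over $K$ has a bounded $Df$-orbit, then $K$ is hyperbolic [S, CFS]. By normalization and compactness, the hypothesis on vectors is equivalent to the absence of critical vectors over $K$.
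- **(T3)** If an area-preserving map has a compact hyperbolic set with nonempty interior, it is Anosov [X, Proposition 1.1].
- **(T4)** A map in $\mathrm{Diff}^\infty_\omega$ with a non-hyperbolic periodic point is a $C^\infty$ limit of such area-preserving maps with positive metric entropy [BT, Theorem A].

**Conventions.** Fix a Riemannian metric with area form $\omega$. Let $R_t$ be rotation by $t$, and put $J=R_{\pi/2}$. Let $\Lambda\geq2$ bound $\|Df^{\pm1}\|$ and the $C^2$ norms of $f^{\pm1}$. Positive constants $c,C$ depend only on $M$, its fixed structures, and $\Lambda$; they may change from line to line. Intervals are finite intervals of integers.

## 2. Critical windows

A *cocycle* is a sequence of linear maps $A_i:E_i\to E_{i+1}$, $i\in\mathbb Z$, between oriented Euclidean planes, with $\det A_i=1$ and $\|A_i\|\le\Lambda$. Write $A_{k\to i}:E_k\to E_i$ for the transition maps. For sequences $v_i\in E_i$, put
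$$(Tv)_i=A_{i-1}v_{i-1},\qquad L=1-T,\qquad \|v\|^2=\sum_i|v_i|^2,\qquad \|v\|_I^2=\sum_{i\in I}|v_i|^2 .$$
The *gap* of the cocycle is the infimum of $\|Lv\|/\|v\|$ over finitely supported $v\ne0$. A hyperbolic periodic cocycle has positive gap, since $L$ then has an inverse with exponentially decaying kernel.

**Definition.** An interval $I$ is *$\varepsilon$-critical* if there is $w\neq0$ such that $w$ and $Lw$ are supported in $I$ and $\|Lw\|\le\varepsilon\|w\|$.

Using the Hilbert–Schmidt norm, we measure the size of $I$ by
$$\Delta(I)^2=\tfrac12\sum_{i,k\in I}\|A_{k\to i}\|_{HS}^2 .$$
This increases with $I$, equals $1$ for a single site, and satisfies $\Delta(I)\ge|I|$.

Choose maps $U_i:\mathbb R^2\to E_i$ of determinant one with $U_{i+1}=A_iU_i$, and set $G_I=\sum_{i\in I}U_i^*U_i$. Then
$$\Delta(I)=\sqrt{\det G_I}.\tag{1}$$
To see this, multiply all $U_i$ on the right by a fixed matrix of determinant one, so that $G_I=d\cdot\mathrm{Id}$. Taking adjugates, a linear operation on $2\times2$ matrices, gives the second of the identities
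$$\sum_{i\in I}U_i^*U_i=d\cdot\mathrm{Id},\qquad \sum_{i\in I}U_i^{-1}(U_i^{-1})^*=d\cdot\mathrm{Id}.\tag{2}$$
Since $A_{k\to i}=U_iU_k^{-1}$, they give $\Delta(I)=d$.

Put $\lambda=1+\Lambda^2$. We use four elementary facts.

**(a)** Adding an adjacent site to $I$ multiplies $\Delta(I)$ by at most $\lambda$. Indeed, the new form $G$ is at most $\lambda G_I$.

**(b)** Let $V_I$ be the lower triangular block matrix $(A_{k\to i})_{k\le i}$, with $i,k\in I$. It inverts the truncation of $L$ to $I$. Since $\|A^{-1}\|_{HS}=\|A\|_{HS}$ in determinant one,
$$\Delta(I)\le\|V_I\|_{HS}\le\sqrt2\,\Delta(I).$$

For the next two facts, let $A'$ be another cocycle with $\|A_i'-A_i\|\le\eta$ whenever $i,i+1\in I$.

**(c)** If $\Delta(I)\le Q$ and $\eta\le1/(4Q)$, then $\Delta'(I)\le3Q$. This follows from (b) and the identity $V_I'=V_I(1-(T'-T)V_I)^{-1}$ between truncated operators.

**(d)** If $I$ is $\varepsilon$-critical for $A$, it is $(\varepsilon+\eta)$-critical for $A'$. The same $w$ works, because it vanishes at the last site of $I$.

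**Lemma 1 (cutting off).** *Let $v$ be a sequence and $B=[a,b]$. There is a sequence $v^B$, equal to $v$ for $i<a$ and to $0$ for $i\geq b$, with*
$$\|Lv^B\|_B\le \frac{\|v\|_B}{\Delta(B)}+\sqrt2\,\|Lv\|_B .$$
*If $v_{a-1}=0$, then $v_i^B=0$ for all $i\ge a$.*

*Proof.* Normalize $U$ as in (2) on $B$, so that $d=\Delta(B)$. Put $\xi=U_{a-1}^{-1}v_{a-1}$. On $B$ we have $v=U\xi+V_BLv$, hence
$$\sqrt d\,|\xi|\le\|v\|_B+\sqrt2\,d\,\|Lv\|_B.$$
For $i\in B$, set $e_i=-d^{-1}(U_i^{-1})^*\xi$. By (2), $\sum_{i\in B}U_i^{-1}e_i=-\xi$ and $\|e\|_B=|\xi|/\sqrt d$. Define $v^B=U\xi+V_Be$ on $B$. Then $v^B_b=0$ and $Lv^B=e$ on $B$, which gives the estimate. If $v_{a-1}=0$, both $\xi$ and $e$ vanish. ∎

**Lemma 2 (critical windows).** *If the gap is less than $\varepsilon\le\frac12$, there is a $C\varepsilon\log(1/\varepsilon)$-critical interval $I$ with $\Delta(I)\le \lambda^2/\varepsilon$.*

*Proof.* Take a finitely supported $v\neq0$ with $\|Lv\|\le\varepsilon\|v\|$. Let $b(a)$ be the least $b\geq a$ with $\Delta[a,b]\ge1/\varepsilon$. This function is nondecreasing, and $\Delta[a,b(a)]\le\lambda/\varepsilon$ by (a).

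Let $a_0$ be the first site in the support of $v$. Given $a_k$, let $a_{k+1}$ be the largest $a>a_k$ with $\Delta[a_k,b(a)]\le\lambda^2/\varepsilon$. The choice $a=a_k+1$ qualifies, by (a). Put
$$b_k=b(a_k),\qquad B_k=[a_k,b_k],\qquad I_k=[a_k,b_{k+1}].$$
Then $\Delta(I_k)\le\lambda^2/\varepsilon$. By maximality of $a_{k+1}$,
$$\Delta[a_k,b_{k+2}]>\lambda^2/\varepsilon\ge2\Delta(B_k).\tag{3}$$

We first bound the overlaps. Suppose $j\in B_k\cap B_{k+2}$. If $G_{[j,b_{k+2}]}\le2G_{[j,b_k]}$, then $G_{[a_k,b_{k+2}]}\le2G_{B_k}$, contradicting (1) and (3). So, relative to $G_{[j,b_k]}$, the form $G_{[j,b_{k+2}]}$ has one eigenvalue above $2$ and the other at least $1$. Thus
$$\Delta[j,b_{k+2}]\ge\sqrt2\,\Delta[j,b_k].$$
The indices $k$ with $j\in B_k$ are consecutive, and for them $1\le\Delta[j,b_k]\le\lambda/\varepsilon$. Hence each site lies in at most $\mu=C\log(1/\varepsilon)$ of the $B_k$. Since $I_k=[a_k,a_{k+1}-1]\cup B_{k+1}$, it lies in at most $\mu+1$ of the $I_k$.

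Now put $w^k=v^{B_{k+1}}-v^{B_k}$. We have $v^{B_0}=0$, and $v^{B_k}=v$ for large $k$, so $v=\sum_k w^k$. Let $e^k$ be the restriction of $Lv^{B_k}$ to $B_k$. Then
$$Lw^k=\mathbf 1_{[a_k,a_{k+1}-1]}Lv+e^{k+1}-e^k,$$
and both $w^k$ and $Lw^k$ are supported in $I_k$. Lemma 1 and the overlap bounds give
$$\sum_k\|Lw^k\|^2\le C\mu\varepsilon^2\|v\|^2\le C\mu(\mu+1)\varepsilon^2\sum_k\|w^k\|^2 .$$
So some nonzero $w^k$ satisfies $\|Lw^k\|\le C\mu\varepsilon\|w^k\|$. ∎

**Lemma 3 (rotating a window).** *Let $A$ be $p$-periodic, and let $I$ be $\varepsilon$-critical with $\varepsilon\le1$. Put $W=I+p\mathbb Z$. There is $t$ with $|t|\le2\varepsilon$ such that, after replacing $A_{i-1}$ by $R_tA_{i-1}$ for all $i\in W$, the product over a period satisfies $|\mathrm{tr}|\le2$.*

*Proof.* For $|\zeta|=1$, let $H_\zeta$ be the space of complexified sequences with $u_{i+p}=\zeta u_i$, with the Hermitian product summed over one period. Let $w$ witness that $I$ is critical, and put
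$$u^\zeta_i=\sum_k\zeta^{-k}w_{i+kp}.$$
By Parseval's identity, the averages over $\zeta$ of $\|u^\zeta\|^2$ and $\|Lu^\zeta\|^2$ are $\|w\|^2$ and $\|Lw\|^2$. So for some $\zeta$, the sequence $u=u^\zeta\in H_\zeta$ is nonzero and satisfies $\|Lu\|\le\varepsilon\|u\|$. Both $u$ and $Lu$ are supported in $W$.

If $L$ is singular on $H_\zeta$, take $t=0$. Otherwise, let $\Pi$ be multiplication by $\mathbf 1_W$ and set
$$S=\Pi J(1+T)(1-T)^{-1}\Pi .$$
Since $T^*JT=J$, for every $v\in H_\zeta$ the number
$$\langle J(v+Tv),v-Tv\rangle=2\operatorname{Re}\langle JTv,v\rangle$$
is real. Thus $S$ is Hermitian. Moreover,
$$\|SLu\|=\|2u-Lu\|\ge\varepsilon^{-1}\|Lu\|.$$
Hence $S$ has a real eigenvalue $\nu$ with $|\nu|\ge1/\varepsilon$.

Write a corresponding eigenvector as $Lv$; it is supported in $W$. Outside $W$ we have $v=Tv$. On $W$ we have $J(v+Tv)=\nu(v-Tv)$, that is,
$$v=(\nu-J)^{-1}(\nu+J)Tv=R_tTv,\qquad t=2\arctan(1/\nu).$$
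So the period matrix of the rotated cocycle has the eigenvalue $\zeta$, of modulus one. ∎

We also note that, for $P\in SL(2,\mathbb R)$, the function
$$t\mapsto\mathrm{tr}(R_tP)=\cos t\,\mathrm{tr}P+\sin t\,\mathrm{tr}(JP)\tag{4}$$
is not constant. If $|\mathrm{tr}P|=2$, then $R_tP$ is elliptic for all small $t\neq0$ of a suitable sign.

## 3. Comparing and closing pseudo-orbits

Let $f\in\mathrm{Diff}^2_\omega$. We view an orbit as a sequence $y_i=f^i(y_0)$ with cocycle $Df(y_i)$.

A *$p$-chain* is a $p$-periodic sequence $z_i\in M$ whose *jumps* $\delta_i=d(f(z_{i-1}),z_i)$ are below a small fixed constant. The period $p$ need not be minimal. Its cocycle $A_i^z$ is $Df(z_i)$ followed by parallel transport from $f(z_i)$ to $z_{i+1}$. We write $\Delta_y$ and $\Delta_z$ for the corresponding sizes of intervals.

Put $F_i=\exp_{z_{i+1}}^{-1}\circ f\circ\exp_{z_i}$. Since $f$ is $C^2$, for $|\xi|\le c$ we have
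$$|F_i(0)|=\delta_{i+1},\qquad \|DF_i(\xi)-A^z_i\|\le C(\delta_{i+1}+|\xi|).\tag{5}$$
Consequently,
$$|F_i(\xi)-A_i^z\xi|\le C(\delta_{i+1}+|\xi|^2),\tag{6}$$
and the same bound holds for $F_i^{-1}$ and $(A_i^z)^{-1}$. If $y$ is a nearby orbit or chain, identify tangent planes by parallel transport. Then
$$\|A_i^y-A_i^z\|\le C\big(d(y_i,z_i)+d(y_{i+1},z_{i+1})\big).\tag{7}$$

The period may be shorter than the window. To handle this, we use the norm
$$[v]_I^2=\sum_{\rho\in\mathbb Z/p\mathbb Z}\ \max_{i\in I\cap\rho}|v_i|^2,$$
where an empty maximum is zero.

**Lemma 4 (comparison).** *Let $z$ be a $p$-chain, $y$ an orbit, $j\in I$, and $Q\ge2$. Suppose that*
$$\min(\Delta_z(I),\Delta_y(I))\le Q,\qquad \eta:=d(y_j,z_j)+[\delta]_I\le \frac{c}{Q^2\log Q}.$$
*Then $d(y_i,z_i)\le CQ\sqrt{\log Q}\,\eta$ for all $i\in I$.*

*Proof.* We first show that, for a $p$-periodic cocycle,
$$[V_Ie]_I\le\sqrt{2(1+\log|I|)}\;\Delta(I)\,[e]_I.\tag{8}$$
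For residue classes $\rho,\rho'$, let $H_{\rho\rho'}^2$ be the sum of $\|A_{k\to i}\|^2$ over all $k\le i$ in $I$ with $i\in\rho$ and $k\in\rho'$. Fix $i\in I\cap\rho$, and let $k_1<\dots<k_n$ be the elements of $I\cap\rho'$ not exceeding $i$.

The pair $(k_h,i)$ has $h$ translates $(k_h-qp,i-qp)$, $0\le q<h$, in $I\times I$. They have the same transition norm, and different values of $h$ give different pairs. Thus $\sum_hh\|A_{k_h\to i}\|^2\le H_{\rho\rho'}^2$. By Cauchy–Schwarz,
$$\sum_h\|A_{k_h\to i}\|\le H_{\rho\rho'}\sqrt{1+\log|I|}.$$
Since $\sum_{\rho,\rho'}H_{\rho\rho'}^2\le2\Delta(I)^2$, a second application of Cauchy–Schwarz gives (8).

We now treat the sites $i\geq j$. The others are treated in the same way using $f^{-1}$. For $n\in I$ with $n\geq j$, put $I_n=[j,n]$.

Suppose first that $\Delta_z(I)\le Q$. Let $\xi_i=\exp_{z_i}^{-1}y_i$. On $I_n$ we have $\xi=V_{I_n}e$, where $e_j=\xi_j$ and, by (6), $|e_i|\le C(\delta_i+|\xi_{i-1}|^2)$ for $i>j$. Hence (8) gives
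$$[\xi]_{I_n}\le K\big(\eta+[\xi]_{I_{n-1}}^2\big),\qquad K=CQ\sqrt{\log Q}.$$
If $4K^2\eta\le1$, induction gives $[\xi]_{I_n}\le2K\eta$. For small $c$, it also keeps the orbit inside the charts. This proves the first case.

Suppose instead that $\Delta_y(I)\le Q$. We show by induction that $\Delta_z(I_n)\le3Q$; this is trivial for $n=j$. If it holds for $n-1$, then $\Delta_z(I_n)\le3\lambda Q$ by (a). After decreasing $c$, the first case bounds the distances on $I_n$ by
$$CQ\sqrt{\log Q}\,\eta\le Cc/Q.$$
For small $c$, (7) and (c) now give $\Delta_z(I_n)\le3Q$. This completes the induction and proves the distance bound. ∎

From now on $0<\gamma\le\gamma_0$, where $\gamma_0$ is sufficiently small in terms of $M$ and $\Lambda$. Put
$$\ell=\log(1/\gamma),\qquad m=\lceil\ell^3/\gamma\rceil,\qquad \sigma_0=\gamma^2\ell^{-6}.$$
For a periodic sequence, let $\|v\|_{(k)}=\max_{|I|=k}\|v\|_I$. Define the *error* of a $p$-chain by
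$$\sigma(z)=\|\delta\|_{(\min(p,m))}.$$
It has the following properties:

- $\sigma(z)\le\sqrt m\,\max_i\delta_i$;
- with only one nonzero jump per period, $\sigma(z)$ is the size of that jump;
- $[\delta]_I\le\sigma(z)$ whenever $|I|\le m$.

**Lemma 5 (closing).** *Let $z$ be a $p$-chain whose points lie on an orbit of gap at least $\gamma/2$. If $\sigma(z)\le\sigma_0$, there is a $p$-periodic orbit $y'$ with*
$$d(y'_i,z_i)\le8\ell^2\sigma(z)/\gamma\qquad\text{for all }i.$$

*Proof.* Put $\varepsilon=\gamma/\ell^2$. We claim that the gap of $z$ is at least $\varepsilon$. Otherwise, Lemma 2 gives a $C\gamma/\ell$-critical interval $I$ with
$$|I|\le\Delta_z(I)\le Q:=\lambda^2\ell^2/\gamma\le m.$$
Choose $j\in I$ and let $y$ be the orbit with $y_j=z_j$. Since $\sigma_0Q^2\log Q\le C/\ell$, Lemma 4 applies and gives $d(y_i,z_i)\le C\gamma\ell^{-7/2}$ on $I$. By (7) and (d), the gap of $y$ is at most $C\gamma/\ell<\gamma/2$. This contradiction proves the claim.

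Next, let $v$ be $p$-periodic and let $k\geq4/\varepsilon$. Choose an interval of length $k$ realizing $\|v\|_{(k)}$. Let $\chi$ equal $1$ there and decrease linearly to zero over $k$ sites on each side. We have
$$L(\chi v)_i=\chi_{i-1}(Lv)_i+(\chi_i-\chi_{i-1})v_i.$$
The claim therefore gives
$$\varepsilon\|v\|_{(k)}\le\|L(\chi v)\|\le\sqrt3\big(\|Lv\|_{(k)}+k^{-1}\|v\|_{(k)}\big),$$
and so
$$\|v\|_{(k)}\le4\varepsilon^{-1}\|Lv\|_{(k)}.\tag{9}$$
This holds for $k=m$. It also holds for $k=p$, because it holds for large multiples of $p$ and $\|v\|_{(qp)}=\sqrt q\,\|v\|_{(p)}$.

Give the finite-dimensional space of $p$-periodic sequences the norm $\|\cdot\|_{(\min(p,m))}$, which dominates the supremum norm. By (9), $L$ is invertible there and $\|L^{-1}\|\le4/\varepsilon$. Define
$$\Phi(\xi)_{i+1}=F_i(\xi_i)-A_i^z\xi_i.$$
The norm of $\Phi(0)$ is $\sigma(z)$. By (5), on the ball of radius $8\sigma(z)/\varepsilon$, the map $L^{-1}\Phi$ has Lipschitz constant at most
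$$C\sigma_0/\varepsilon^2=C\ell^{-2}\le\tfrac12 .$$
It therefore preserves this ball and has a fixed point $\xi$. Take $y_i'=\exp_{z_i}\xi_i$. ∎

## 4. Isolating a critical window

In this section $f$ is not perturbed. Only the periodic orbit changes.

**Proposition 6.** *Let $x$ be a periodic orbit of minimal period $p_0$ and gap $\gamma\in(0,\gamma_0]$. Assume one of the following.*

- **(G)** *Every periodic orbit of period at most $p_0$ has gap at least $\gamma/2$. In this case put $s=\gamma^2\ell^{-8}$.*
- **(L)** *There is a point $x^*$ of $x$ such that every periodic orbit of period at most $p_0$ meeting the ball $B(x^*,\gamma)$ has gap at least $\gamma/2$. In this case put $s=\gamma^7\ell^{-22}$.*

*Then there are a periodic orbit $y$ and a $C\gamma\ell$-critical interval $I$ for $y$ such that each $y_j$, $j\in I$, is at distance at least $s$ from every other point of $y$. In case (L), $y$ meets $B(x^*,\gamma)$.*

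*Proof.* Apply Lemma 2 with $\varepsilon=2\gamma$. It gives a $C\gamma\ell$-critical interval $I$ for $x$ with $\Delta_x(I)\le Q:=\lambda^2/\gamma$. In particular, $|I|\le m$. Shift time so that $0\in I$.

Call a $p$-periodic orbit $y$ *admissible* if:

- $p\le p_0$;
- $d(y_i,x_i)\le\gamma/\ell$ for all $i\in I$;
- in case (L), it carries a marked point within $\gamma/\ell$ of $x^*$.

The orbit $x$ is admissible, with mark $x^*$. By hypothesis, an admissible orbit has gap at least $\gamma/2$. By (7), (c) and (d), it also satisfies $\Delta_y(I)\le3Q$, and $I$ is $C\gamma\ell$-critical for it.

*Moves.* Let $y$ be admissible and let $\sigma\le\sigma_0$. Let $z$ be a chain of period at most $p_0$, made of points of $y$, such that
$$\sigma(z)\le\sigma,\qquad d(z_j,y_j)\le\sigma\quad\text{for some }j\in I.$$
In case (L), require that $z$ contain the marked point.

Lemma 4 gives $d(z_i,y_i)\le C\sqrt\ell\,\sigma/\gamma$ on $I$. Lemma 5 closes $z$ to a periodic orbit $y'$, which inherits the mark. Passing from $y$ to $y'$ displaces the mark, and each point indexed by $I$, by at most $9\ell^2\sigma/\gamma$. We call this a *move of cost $\sigma$*.

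Starting from $x$, moves of total cost at most $2\sigma_0$ cause total displacement at most $18\gamma\ell^{-4}\le\gamma/\ell$. By induction, all orbits obtained in this way are admissible.

*The first move bounds the period.* Partition $M$ into at most $Cm/\sigma_0^2$ cells of diameter at most $\sigma_0/\sqrt m$. In case (L), write $x^*=x_k$ with $0\le k<p_0$. In case (G), put $k=0$. Consider the two strings
$$(x_0,\dots,x_k),\qquad(x_k,\dots,x_{p_0}).$$
Whenever a string $(z_0,\dots,z_n)$ has $z_i$ and $z_{i'}$ in the same cell, with $1\le i<i'\le n$, delete $z_i,\dots,z_{i'-1}$. This preserves the endpoints. It also preserves the property that the image of each point lies in the same cell as the next point.

When no deletion remains, each string has at most as many steps as there are cells. Concatenate the strings and repeat periodically. We get a chain $z$ through $x_k$, with $z_0=x_0$ and $\sigma(z)\le\sigma_0$. Its period is at most $p_0$, and at most
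$$Cm/\sigma_0^2\le N:=\gamma^{-5}\ell^{16}.$$
Make the corresponding move, of cost $\sigma_0$.

*Further moves remove close returns.* Suppose the current $p$-periodic orbit $y$ satisfies $d(y_j,y_{j+q})<s$ for some $j\in I$ and $0<q<p$. Consider the two words
$$(y_j,\dots,y_{j+q-1}),\qquad (y_{j+q},\dots,y_{j+p-1}).$$
In case (G), choose the shorter one. In case (L), choose the one containing the mark. Repeat it periodically, placing its first letter at time $j$.

The resulting chain has at most one nonzero jump per period, of size less than $s$. It also satisfies $d(z_j,y_j)<s$. So it defines a move of cost $s$.

In case (G), each such move at least halves the period, so there can be at most $\log_2N\le\ell^2$ of them. In case (L), each lowers the period, so there can be at most $N$. In both cases their total cost is at most $\sigma_0$. The process therefore stays admissible and terminates. The final orbit has the required separation. ∎

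**Proposition 7.** *Under the hypotheses of Proposition 6, there is $h\in\mathrm{Diff}^\infty_\omega$ such that $y$ is an elliptic periodic orbit of $g=h\circ f$ and, for $0\le\alpha\le1$,*
$$\|g-f\|_{C^{1+\alpha}}\le\begin{cases}C\gamma^{1-2\alpha}\ell^{9}&\text{in case (G)},\\ C\gamma^{1-7\alpha}\ell^{23}&\text{in case (L)}.\end{cases}$$

*Proof.* By Lemma 3, rotations of angle at most $C\gamma\ell$ at the points of the set $\{y_j:j\in I\}$ give a period matrix with $|\mathrm{tr}|\le2$. By (4), an arbitrarily small change of one angle makes the inequality strict.

At each of these points, choose a centered Darboux chart whose derivative at the origin is an isometry. By compactness, the charts can be chosen with uniform size and uniform $C^3$ bounds. Fix a smooth function $\beta$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. In each chart use the area-preserving twist
$$\xi\mapsto R_{t\beta(|\xi|/(cs))}\,\xi,$$
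where $t$ is the required angle.

For small $c$, the supports are disjoint and each contains exactly one point of $y$. Let $h$ be the product of these twists. It fixes $y$ pointwise and has the required derivatives. Since the supports are disjoint,
$$\|g-f\|_{C^1}\le C\gamma\ell,\qquad \|g-f\|_{C^2}\le C\gamma\ell/s.$$
Interpolation gives $\|g-f\|_{C^{1+\alpha}}\le C\gamma\ell s^{-\alpha}$, which implies the stated bounds. ∎

## 5. Proofs of the main results

The following lemma connects critical vectors with small gaps.

**Lemma 8.** *Suppose $f$ has a critical vector $u$ at a point $q$. If $f_k\to f$ in $C^1$ and $q_k\to q$, then the gaps of the $f_k$-orbits of $q_k$ tend to zero.*

*Proof.* The sequence $v_i=\max(0,1-|i|/n)\,Df^iu$ satisfies $\|v\|\ge1$ and $\|Lv\|\le\sqrt{2/n}$. It involves finitely many iterates. By continuity, the upper limit of the gaps is at most $\sqrt{2/n}$, for every $n$. ∎

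**Proof of Theorem A.** By Poincaré recurrence, $f$ is chain recurrent on $M$. Since it is not Anosov, (T2) gives a critical vector at some point $q$. By (T1), choose typical maps $f_k\to f$ in $C^2$ and periodic points $q_k\to q$ of $f_k$. One constant $\Lambda$ works for all $f_k$.

If $f_k$ has a non-hyperbolic periodic orbit, then by (4) an arbitrarily $C^\infty$-small twist makes it elliptic. So we may assume that all periodic orbits of all $f_k$ are hyperbolic.

Among the finitely many periodic orbits of $f_k$ whose period is at most that of $q_k$, choose one with the smallest gap $\gamma_k$. It satisfies (G). We have $\gamma_k>0$, and $\gamma_k\to0$ by Lemma 8. For large $k$, Proposition 7 gives a smooth $g_k$ with an elliptic orbit and
$$\|g_k-f_k\|_{C^r}\le C\gamma_k^{\,3-2r}\log^9(1/\gamma_k)\longrightarrow0.\qquad∎$$

**Proof of Theorem B.** Let $U$ be the open set. We may assume $U\neq M$. Elliptic orbits persist under $C^1$-small area-preserving perturbations. By Theorem A and (T1), we may therefore assume that $f$ is typical and not Anosov. As above, we may also assume that all periodic orbits meeting $U$ are hyperbolic.

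For such an orbit $O$, let $\gamma(O)>0$ be its gap and put
$$\psi(O)=\max_{q\in O}d(q,M\setminus U)>0.$$
We claim that $\inf_O\gamma(O)/\psi(O)=0$. Suppose not, and choose a nonempty open set $U'$ with closure in $U$. The periodic orbits meeting $U'$ then have gaps bounded away from zero. Let $K$ be the closure of their union. It contains $U'$, and $f|_K$ is chain recurrent. By Lemma 8, it carries no critical vector. Thus (T2) and (T3) make $f$ Anosov, a contradiction.

Let $O_n$ minimize $\gamma/\psi$ among the periodic orbits of period at most $n$ that meet $U$. Then $\gamma(O_n)/\psi(O_n)\to0$, and hence $\gamma(O_n)\to0$. Take $n$ so large that $\gamma(O_n)\le\psi(O_n)/2$, and let $x^*\in O_n$ realize $\psi(O_n)$.

Any periodic orbit $O$ of period at most $n$ meeting $B(x^*,\gamma(O_n))$ has $\psi(O)\geq\psi(O_n)/2$. By minimality, $\gamma(O)\ge\gamma(O_n)/2$. So (L) holds.

Proposition 7 now gives an elliptic orbit meeting $B(x^*,\gamma(O_n))\subset U$. The $C^r$ size of the perturbation tends to zero, because $1-7(r-1)>0$. ∎

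For the corollaries we need a standard local perturbation.

**Lemma 9.** *Let $r<2$. A map $g\in\mathrm{Diff}^\infty_\omega$ with an elliptic orbit is a $C^r$ limit of maps in $\mathrm{Diff}^\infty_\omega$ having an iterate equal to the identity on an open disc.*

*Proof.* By (4), after an arbitrarily small twist, the period matrix $P$ at a point of the orbit has finite order. Let $\phi$ be the return map in a Darboux chart centered there. The germ $P\circ\phi^{-1}$ is tangent to the identity. It therefore has a generating function $xY+S(x,Y)$, where the $2$-jet of $S$ vanishes at $0$.

Cut off $S$ at a small scale $\rho$. The result is $O(\rho)$ in $C^2$ and $O(1)$ in $C^3$. It generates an area-preserving map $h_\rho$, supported near $0$ and equal to $P\circ\phi^{-1}$ on a smaller neighborhood. The difference $h_\rho-\mathrm{id}$ is $O(\rho)$ in $C^1$ and $O(1)$ in $C^2$, hence $O(\rho^{2-r})$ in $C^r$. The return map of $h_\rho\circ g$ equals $P$ near $0$. ∎

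**Proof of Corollary C.** The Anosov property is $C^1$-open. Area-preserving $C^2$ Anosov maps are structurally stable and ergodic, by Anosov's theorems. So condition 1 implies the others.

If $f$ is not Anosov, Theorem A and Lemma 9 approximate it by maps with an open disc of points of a common period. These maps have non-hyperbolic periodic orbits and are neither transitive nor ergodic. They also have uncountably many periodic points. They are therefore not conjugate to typical maps, which accumulate on $f$ as well. So conditions 2–5 all fail. ∎

**Proof of Corollary D.** Item 1 follows from Theorem A and the openness of both properties.

For item 2, apply Lemma 9. Inside the resulting periodic region, choose a small disc that is disjoint from its iterates until it returns by the identity. Compose with a short-time map of a Hamiltonian flow supported in this disc and having a saddle with a separatrix loop. The return map is this short-time map, so the stable and unstable manifolds of the saddle meet non-transversally.

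Item 3 follows from Theorem A and (T4), since smooth area-preserving Anosov maps have positive metric entropy.

Finally, let $r<8/7$ and let $(U_n)$ be a countable basis of nonempty open sets. By Theorem B, the maps that are Anosov or have an elliptic point in $U_n$ form an open dense subset of $\mathcal D^r$. Their intersection over $n$ is the required residual set. ∎
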